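\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{xspace}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\SFL}{\textbf{SFL}\xspace}
\newcommand{\SJRP}{\textbf{SJRP}\xspace}
\newcommand{\st}{\mbox{s.t.}}
\newcommand{\hf}{\hat f}
\newcommand{\size}{\operatorname{size}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{On the Integrality Gap and Approximability of Submodular Facility Location and Joint Replenishment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In {\em submodular facility location} (\SFL) and in the {\em submodular joint replenishment
problem} (\SJRP), we assign $N$ clients to facilities, or $N$ items to days. Each facility or day
pays $f(S)$ for the set $S$ that it serves, where $f$ is monotone and submodular. Both problems have
$O(\log\log N)$-approximation algorithms, and it has been open whether a constant factor is
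possible. We prove that in the value-oracle model it is not. The natural linear-programming (LP)
relaxations of both problems have integrality gap $\Omega(\log\log\log N)$, already for coverage
functions and, in the case of \SFL, for tree metrics. The same bound holds for every algorithm that
makes at most $2^{N^{1/3}}$ value queries. For \SJRP we also give a rounding algorithm with
guarantee $O((\log\log\log N)^2)$. The integrality gap and the approximability of \SJRP are
therefore both $(\log\log\log N)^{\Theta(1)}$.
\end{abstract}

\section{Introduction and Background}

Let $V$ be a set of size $N$, and let $f:2^V\to\mathbb{R}_{\ge0}$ be monotone and submodular with
$f(\emptyset)=0$. As usual, $f$ is accessed through a {\em value oracle}, which returns $f(S)$ on
input $S$.

In {\em submodular facility location} (\SFL), $V$ is a set of clients that lie, together with a set
of facilities, in a metric space with distance $d$. We assign each client to a facility. We pay the
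distance from each client to its facility, and we pay $f(S_i)$ for the set $S_i$ assigned to each
facility $i$.

In the {\em submodular joint replenishment problem} (\SJRP), $V$ is a set of items, and there are
days $1,\ldots,T$. A {\em demand} $(v,t)$ asks that item $v$ be ordered on some day $s\le t$. Serving
it from day $s$ incurs a holding cost $H_{vt}(s)\in[0,\infty]$ that is non-increasing in $s$. We
choose a set $S_s$ of items to order on each day $s$, and we pay $\sum_s f(S_s)$ plus the holding
costs.

The natural relaxations use the Lov\'asz extension
$\hf(y)=\int_0^\infty f(\{v:y_v>\theta\})\,d\theta$. On non-negative vectors, $\hf$ is monotone,
convex and positively homogeneous, and hence subadditive~\cite{Lo83}. For \SFL the relaxation is
\begin{equation}\label{sfllp}\tag{SFL-LP}
\min\ \sum_i \hf(y^i)+\sum_{i,v}d(i,v)\,y^i_v \qquad
\st\quad \sum_i y^i_v=1\ \ \forall v,\qquad y\ge0,
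\end{equation}
and for \SJRP it is
\begin{alignat}{2}
\min &\quad& \sum_s\hf(y^s)&+\sum_{(v,t)}\sum_{s\le t}H_{vt}(s)\,x^{vt}_s \label{jrplp}\tag{SJRP-LP}\\
\st && \sum_{s\le t}x^{vt}_s&=1 \qquad \forall (v,t) \notag\\
&& 0\le x^{vt}_s&\le y^s_v \qquad \forall (v,t),\ s\le t. \notag
\end{alignat}
These are equivalent to the configuration LPs, which have one variable for each facility or day and
each subset of $V$. Both can be solved in polynomial time by the ellipsoid method~\cite{GLS}.

Svitkina and Tardos~\cite{ST} gave an $O(\log N)$-approximation for \SFL and a constant-factor
approximation for hierarchical cost functions. They asked whether a constant factor is possible for
every $f$. Abbasi et al.~\cite{AB+24} improved the general bound to $O(\log\log N)$ by rounding the
LP.

Cheung, Elmachtoub, Levi and Shmoys~\cite{CELS} obtained constant factors for \SJRP with tree,
laminar and cardinality cost functions. For general $f$, Nagarajan and Shi~\cite{NS} gave an
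$O(\log T)$-approximation, and Bosman and Olver~\cite{BO} improved this to
$O(\log\log\min\{N,T\})$, again relative to the LP.

These are the best guarantees known to us. We know of no earlier superconstant lower bound for either
problem or either relaxation.

\vspace{-1ex}
\paragraph{Our contributions.}
We answer the constant-factor question in the negative for both problems. We begin with the
relaxations.

\begin{theorem}\label{thm:gap}
The integrality gaps of \eqref{sfllp} and \eqref{jrplp} are $\Omega(\log\log\log N)$. This holds even
if $f$ is a coverage function, the metric of \SFL is a tree metric, and the horizon $T$ of \SJRP is
polynomially related to $N$.
\end{theorem}

No other relaxation or algorithmic technique can do better. The next theorem needs no complexity
assumption.

\begin{theorem}\label{thm:oracle}
Every randomized algorithm for \SFL or \SJRP that makes at most $2^{N^{1/3}}$ value queries has
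approximation ratio $\Omega(\log\log\log N)$.
\end{theorem}

A triple logarithm might look like an artifact of the proof. For \SJRP it is the true order of growth,
up to a square.

\begin{theorem}\label{thm:alg}
There is a deterministic polynomial-time algorithm for \SJRP whose cost is at most
$O\bigl((\log\log\log\min\{N,T\})^2\bigr)$ times the optimum value of \eqref{jrplp}.
\end{theorem}

We do not determine the exponent between $1$ and $2$, and for \SFL the upper bound remains
$O(\log\log N)$. Theorem~\ref{thm:oracle} is a query bound; we do not prove NP-hardness for explicitly
given functions.

Our instance resembles, in its use of layers, the one by which K\"onemann, Olver, Pashkovich, Ravi, Swamy and
Vygen~\cite{KO+17} showed that the prize-collecting Steiner forest LP has gap at least $9/4$. They hang
copies of a gadget below one another in many layers. Each copy has demands of its own, which force a
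purchase even when that purchase is useless for the connection to the root. They then walk down a
chain of copies and bound this waste one layer at a time, by conditioning on the layers above. In their
instance the resulting recursion converges to a constant. In ours, at least half of the layers force a
purchase, each purchase is useless for the rest of the chain with probability at least $1/2$, and
these losses add up (Claim~\ref{cl:chain}).

We borrow three ideas. Replacing a point of an ordered set by a depth on a root-leaf path, and
following heavy paths, are standard in work on the interior-point problem in differential
privacy~\cite{BNSV,KL+20}. Hiding a random structure inside a matroid rank function is the method
of~\cite{GHIM,SF}. The preprocessing in the Appendix follows~\cite{NS,BO}.

\section{The Integrality Gap for \SFL and \SJRP}

We start from a set-cover example. There are $2m$ locations, and one item for each set of $m$
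locations. An item must be served at one of its own locations, and each location in use costs $1$.
The fractional cost is $2$ and the integral cost is $m+1$. In \SJRP, however, an item may use any day
between its first and its last location, so two days in the middle serve everything.

The construction removes this escape. It overlays many copies of the example, which share their first
locations and then branch apart. A day that is opened between two locations is charged to every copy
that shares the earlier locations, although it helps few of them.

\subsection{The Layered Construction}\label{sec:construction}

Fix an integer $m\ge1$, and put
\[ n:=2m,\qquad L:=2^n-1,\qquad D:=2^{L+2},\qquad r:=D^3. \]

Take the complete binary tree with $n$ layers and number its nodes $1,\ldots,L$ in preorder. We call
these numbers {\em levels}. The subtree of $a$ is then an interval $I(a)$ whose first element is $a$.
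A {\em branch} is a root-leaf path $b=(b_1,\ldots,b_n)$. There are $2^{n-1}$ branches, and each
satisfies $b_1<\cdots<b_n$ and $I(b_1)\supset\cdots\supset I(b_n)$.

An {\em anchor} is an integer $z$ with $D/2<z\le D$. For each level $a$, let $\delta_a:=2^{L+1-a}$ and
$q_a(z):=\delta_a(\lfloor z/\delta_a\rfloor-1)$. Thus $q_a(z)$ is a multiple of $\delta_a$, and
\begin{equation}\label{eq:q}
\delta_a\le z-q_a(z)<2\delta_a .
\end{equation}
In particular, $1\le q_1(z)<\cdots<q_L(z)\le D$.

Let $G$ be the complete $r$-ary tree with leaves at height $0$ and root at height $D+1$, and let $T$
be its number of nodes. These nodes will be the days, or the facilities. For each $\kappa$ with
$0\le\kappa\le D$, fix a partition of the leaves into {\em $\kappa$-bundles}. A $\kappa$-bundle
consists of $r$ leaves, one below each child of some node of height $\kappa+1$.

There is an {\em item} $v=(w,z,b,A)$ for every leaf $w$ of $G$, anchor $z$, branch $b$, and set
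$A\subseteq\{1,\ldots,n\}$ of size $m$. For $i\in A$, the {\em $i$th stop} of $v$ is the ancestor of
$w$ at height $q_{b_i}(z)$. We write $h^-(v)$ and $h^+(v)$ for the heights of its lowest and highest
stops.

Next we define the {\em resources}, which are sets of items. Let $Q(\kappa,a)$ consist of the two
multiples of $\delta_a$ in $(\kappa-2\delta_a,\kappa]$.
\begin{itemize}
\item For each $\kappa\in\{1,\ldots,D\}$, branch $b$ and $\kappa$-bundle $W$, there is a {\em main
resource} $R(\kappa,b,W)$. It contains the item $(w,z,b',A)$ if $w\in W$ and every $i\in A$ satisfies
\begin{equation}\label{eq:member}
q_{b'_i}(z)>\kappa\qquad\text{or}\qquad q_{b'_i}(z)\in Q(\kappa,b_i).
\end{equation}
\item For each $z,b,A$ and each $(q_{b_{\min A}}(z)-1)$-bundle $W$, the set $\{(w,z,b,A):w\in W\}$ is
a {\em guard}. We take $D^2$ copies of every guard. Guards are needed only for \SFL.
\end{itemize}
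Let $f(S)$ be the number of resources, counted with multiplicity, that meet $S$. This is a coverage
function, and $\hf(y)=\sum_R\max_{v\in R}y_v$.

Put $\Lambda:=D\,2^{n-1}r^{D+1}$. Since $2^n\le D$, the number $N_0$ of items satisfies
\begin{equation}\label{eq:count}
N_0=\tfrac12\tbinom nm\Lambda\le D\Lambda ,
\end{equation}
and each item lies in at most $D2^{n-1}\le D^2$ main resources. We also have $T/2\le N_0\le T^2$ and
$\log\log\log T=\Theta(m)$.

For a resource $R$, let $n_i(R)$ be the number of nodes that are the $i$th stop of some item of $R$.
Define $\size(R):=\frac1m\sum_i n_i(R)$.

\begin{claim}\label{cl:size}
Counting multiplicities, $\sum_R\size(R)\le7\Lambda$.
\end{claim}
\begin{proof}
Consider $R=R(\kappa,b,W)$. By \eqref{eq:member}, an $i$th stop of height at most $\kappa$ is determined
by a leaf in $W$ and a height in $Q(\kappa,b_i)$. Higher stops are common ancestors of all of $W$.
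Hence $n_i(R)\le2r+D\le3r$, and $\size(R)\le6r$. There are $\Lambda/r$ main resources.

All items of a guard have the same stops, so a guard has size $1$. By \eqref{eq:count}, there are
$D^2N_0/r\le\Lambda$ guards, counted with multiplicity.
\end{proof}

\subsection{Lower Bound on the Cost of a Placement}

A {\em placement} assigns each item to a node of $G$. The {\em height} $p(v)$ of an item
$v=(w,z,b,A)$ is the height of the lowest common ancestor of $w$ and the node assigned to $v$. A
placement is {\em proper} if $h^-(v)\le p(v)\le h^+(v)$ for all $v$. Its {\em main cost} is the sum,
over the main resources $R$, of the number of distinct nodes used by the items of $R$. Throughout this
subsection we fix a proper placement.

We first translate heights into levels. Let $v=(w,z,b,A)$ and $p=p(v)$. By \eqref{eq:q}, we have
$\delta_{b_{\max A}}\le z-p<2\delta_{b_{\min A}}$. Define the {\em level} $g=g(v)$ to be the largest
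$a\le b_{\max A}$ with $z-p<4\delta_a$. Then $b_{\min A}\le g\le b_{\max A}$, and
\begin{equation}\label{eq:level}
\delta_g\le z-p<4\delta_g,\qquad\text{with }\ z-p\ge2\delta_g\ \text{ if }g<b_{\max A}.
\end{equation}

Fix $w$, $z$ and a branch $b$. For $1\le j\le n$, let $C_j=C_j(w,z,b)$ be the set of levels $g(v)$ of
those items $v=(w,z,b',A)$ for which
\begin{equation}\label{eq:witness}
\text{every $i\in A$ with $b'_i\le g(v)$ satisfies $i\le j$ and $b'_i=b_i$.}
\end{equation}
One may think of $C_j$ as the purchases that the first $j$ layers of $b$ have already caused, whatever
happens further down. Note that $C_1\subseteq\cdots\subseteq C_n$, and that $C_j$ depends on $b$ only
through $b_1,\ldots,b_j$. The first claim says that many purchases accumulate along a typical branch.
The second says that the main resources pay for them.

\begin{claim}\label{cl:chain}
For all $w$ and $z$, a uniformly random branch $b$ satisfies $\E\,|C_n(w,z,b)|\ge(m+1)/2$.
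\end{claim}
\begin{proof}
Call layer $j$ {\em forced} if $C_j\cap I(b_j)\ne\emptyset$. Let $A$ be any set of $m$ layers, let $g$
be the level of the item $(w,z,b,A)$, and let $j$ be the largest index in $A$ with $b_j\le g$. This item
satisfies \eqref{eq:witness}, so $g\in C_j$. Moreover, $b_j\le g\le b_{\max A}$, and the interval
$I(b_j)$ contains both $b_j$ and $b_{\max A}$. So $g\in I(b_j)$, and $j$ is forced. Thus every set of
$m$ layers contains a forced layer. Since $n=2m$, at least $m+1$ layers are forced, and so
\begin{equation}\label{eq:forced}
\sum_{j=1}^n|C_j\cap I(b_j)|\ge m+1\qquad\text{for every branch }b.
\end{equation}

Now condition on $b_1,\ldots,b_j$. This determines $C_j$, while $b_{j+1}$ is still a uniformly random
child of $b_j$. Each element of $C_j\cap I(b_j)$ therefore lies outside $I(b_{j+1})$ with probability at
least $1/2$; here we put $I(b_{n+1}):=\emptyset$. As $C_j\subseteq C_n$, we obtain
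\[ \E\,\bigl|C_n\cap\bigl(I(b_j)\setminus I(b_{j+1})\bigr)\bigr|\ \ge\ \tfrac12\,\E\,|C_j\cap I(b_j)| . \]
The sets $I(b_j)\setminus I(b_{j+1})$ are disjoint. Summing over $j$ and using \eqref{eq:forced} proves
the claim.
\end{proof}

Let $P(w,\kappa,b)$ be the set of heights $p(v)\le\kappa$ of the items $v\in R(\kappa,b,W)$ with leaf
$w$, where $W$ is the $\kappa$-bundle containing $w$.

\begin{claim}\label{cl:anchor}
For all $w$ and $b$, we have
$\sum_{\kappa=1}^D|P(w,\kappa,b)|\ge\frac18\sum_z|C_n(w,z,b)|$.
\end{claim}
\begin{proof}
For each anchor $z$ and each $g\in C_n(w,z,b)$, choose an item $v=(w,z,b',A)$ of level $g$ that satisfies
\eqref{eq:witness} with $j=n$, and let $p:=p(v)$. We {\em mark} the pair $(\kappa,g)$ for each of the
$\delta_g/2$ integers $\kappa$ with
\begin{equation}\label{eq:mark}
\delta_g/2\le\kappa-p<\delta_g .
\end{equation}
By \eqref{eq:level}, each such $\kappa$ satisfies $0<z-\kappa<4\delta_g$. In particular,
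$1\le\kappa\le D$.

We check that $v$ satisfies \eqref{eq:member} for each such $\kappa$. Let $i\in A$.
\begin{itemize}
\item If $b'_i>g$, then $g<b'_{\max A}$. By \eqref{eq:q}, \eqref{eq:level} and \eqref{eq:mark},
\[ q_{b'_i}(z)>z-2\delta_{b'_i}\ge z-\delta_g\ge p+\delta_g>\kappa . \]
\item If $b'_i\le g$, then $b'_i=b_i$. So $q_{b'_i}(z)$ is a multiple of $\delta_{b_i}$ that exceeds
$z-2\delta_{b_i}>\kappa-2\delta_{b_i}$. It is therefore larger than $\kappa$ or lies in $Q(\kappa,b_i)$.
\end{itemize}
Hence $p\in P(w,\kappa,b)$.

By \eqref{eq:mark}, the difference $\kappa-p$ determines $g$. So $|P(w,\kappa,b)|$ is at least the number
of marked pairs with first entry $\kappa$. Finally, each pair $(z,g)$ marks $\delta_g/2$ pairs, and each
pair $(\kappa,g)$ is marked by at most $4\delta_g$ anchors. The number of marked pairs is thus at least
$\frac18\sum_z|C_n(w,z,b)|$.
\end{proof}

\begin{claim}\label{cl:proper}
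Every proper placement has main cost at least $(m+1)\Lambda/32$.
\end{claim}
\begin{proof}
Consider $R(\kappa,b,W)$. An item with leaf $w$ and height at most $\kappa$ is placed in the subtree of
the ancestor of $w$ at height $\kappa$. These subtrees are disjoint for distinct $w\in W$. Items with the
same leaf and different heights use different nodes. So this resource uses at least
$\sum_{w\in W}|P(w,\kappa,b)|$ nodes. By Claims~\ref{cl:anchor} and~\ref{cl:chain}, the main cost is at
least
\[ \sum_{w,b,\kappa}|P(w,\kappa,b)|\ \ge\ \frac18\sum_{w,z,b}|C_n(w,z,b)|
\ \ge\ \frac18\cdot r^{D+1}\cdot\frac D2\cdot2^{n-1}\cdot\frac{m+1}2
\ =\ \frac{(m+1)\Lambda}{32}. \qedhere \]
\end{proof}

\subsection{From Placements to \SJRP and \SFL}\label{sec:instances}

We now prove Theorem~\ref{thm:gap}. In both instances, the fractional solution sends $1/m$ of each item to
each of its $m$ stops. By Claim~\ref{cl:size}, the $\hf$-terms of this solution sum to at most $7\Lambda$.

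\paragraph{Joint replenishment.}
The days are the nodes of $G$ in postorder. Each item has one demand, due at its highest stop. Its holding
cost is $0$ from its lowest stop onwards, and is infinite before that day. All stops lie in this window, so
the LP value is at most $7\Lambda$.

Every day in the window of $v$ lies in the subtree of the highest stop of $v$, and none is a proper
descendant of its lowest stop. Choosing one order in the window of each item therefore turns a solution of
finite cost into a proper placement. By Claim~\ref{cl:proper}, the solution costs at least
$(m+1)\Lambda/32$.

\paragraph{Facility location.}
The facilities are the nodes of $G$. An edge between heights $h-1$ and $h$ has length $r^{h-D}/D$. An item
$v$ is represented by $r^{D-h^+(v)}$ clients located at its leaf, and the cost of a set of clients is $f$ of
the set of items that they represent. There are at most $T^3$ clients.

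Suppose that all clients of $v$ use the same node. If $p(v)\le h^+(v)$, their total distance is at most
$4/D$. If $p(v)>h^+(v)$, it is at least $r/D=D^2$. By \eqref{eq:count}, the LP value is at most
$7\Lambda+4N_0/D\le11\Lambda$.

Consider any solution. For each item, move all its clients to the nearest facility used by one of them. This
does not increase the cost, and it gives a placement. Every item with $p(v)>h^+(v)$ pays at least $D^2$ in
distance. Within one guard, the items with $p(v)<h^-(v)$ are placed in disjoint subtrees, so each of them
accounts for $D^2$ in the cost of the guards.

Now move every item of either kind to one of its stops. Each move increases the main cost by at most $D^2$,
and the result is a proper placement. Its main cost is thus at most the total cost of the original solution.
By Claim~\ref{cl:proper}, that total is at least $(m+1)\Lambda/32$.

\medskip
Both gaps are therefore at least $(m+1)/352$. In both instances $T/2\le N\le T^3$, so
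$m=\Theta(\log\log\log N)$. This proves Theorem~\ref{thm:gap}.

\subsection{Algorithms with Value-Oracle Access}

To prove Theorem~\ref{thm:oracle}, we hide an integral solution that is nearly as cheap as the fractional
one. Let $c:=2T^3$ and $K:=mc/2$. Take $K$ copies of the items (or clients) of the instance in
Section~\ref{sec:instances}, keeping the same days (or facilities). Then $N\le T^7$. Give everything that
stems from the $k$th copy of an item $(w,z,b,A)$ the {\em type} $(A,k)$. For a set $S$ and a resource $R$,
let $\pi_R(S)$ be the set of types of those members of $S$ that stem from items of $R$.

Independently for each type $(A,k)$, choose a {\em label} uniformly from $A$. Let $V_i$ be the set of types
with label $i$. For a set $X$ of types, define
\[ \phi_0(X):=\min\{K,\ |X|\},\qquad
\phi_1(X):=\min\Bigl\{K,\ \sum_{i=1}^n\min\{c,\,|X\cap V_i|\}\Bigr\}. \]
Both are rank functions of laminar matroids. Hence $f_j(S):=\sum_R\phi_j(\pi_R(S))$ is monotone and
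submodular for $j=0,1$.

\begin{claim}\label{cl:yesno}
With cost function $f_0$, every solution costs at least $K(m+1)\Lambda/32$. With cost function $f_1$, for
every choice of labels, some solution costs at most $18K\Lambda$.
\end{claim}
\begin{proof}
The value $\phi_0(X)$ is at least the number of indices $k$ that occur in $X$. So a solution costs at least
as much under $f_0$ as its $K$ restrictions to the single copies cost in total under $f$. The first bound
now follows from Section~\ref{sec:instances}.

For the second bound, serve everything with label $i$ at its $i$th stop. We have $\phi_1(V_i)\le c$. By
subadditivity, a resource $R$ contributes at most $\sum_i c\,n_i(R)=2K\size(R)$. This totals at most
$14K\Lambda$ by Claim~\ref{cl:size}. There is no holding cost, and the distances total at most $4K\Lambda$.
\end{proof}

\begin{claim}\label{cl:hide}
For every fixed set $S$, the probability that $f_0(S)\ne f_1(S)$ is at most $T^3e^{-T^3/3}$.
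\end{claim}
\begin{proof}
Fix a set $X$ of types, and a subset $X'\subseteq X$ of size $\phi_0(X)$. Each $|X'\cap V_i|$ is a sum of
independent indicators with mean at most $K/m=c/2$. By the Chernoff bound, it exceeds $c$ with probability
at most $e^{-c/6}$. If this happens for no $i$, then $\phi_1(X)\ge|X'|=\phi_0(X)$. The reverse inequality
always holds. Now take a union bound over the $n\le T$ labels and the at most $T^2$ distinct resources.
\end{proof}

Fix the random bits of an algorithm and run it on $f_0$. Its queries, and the at most $T$ sets that form its
output, do not depend on the labels. There are at most $2^{T^{7/3}}+T$ of these sets. By
Claim~\ref{cl:hide}, $f_1$ agrees with $f_0$ on all of them with probability $1-o(1)$. In that event the
algorithm returns the same solution on $f_1$, and this solution has the same cost.

By averaging, there is a fixed choice of labels for which this event has probability $1-o(1)$ over the
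random bits. By Claim~\ref{cl:yesno}, the algorithm then exceeds the optimum by a factor of at least
$(m+1)/576$. This proves Theorem~\ref{thm:oracle}.

\section{A Rounding Algorithm for \SJRP}

This section proves Theorem~\ref{thm:alg}. A {\em window instance} consists of a set of demands and a
monotone submodular function $f$ on this set. Each demand $e$ has an interval of days, its {\em window}, and
a probability distribution $y_e$ on that interval. The {\em fractional cost} is $c_0:=\sum_t\hf(y(t))$, where
$y(t):=(y_e(t))_e$. The task is to serve each demand on a day of its window.

By Claim~\ref{cl:reduce} in the Appendix, it suffices to solve window instances with horizon $T$ at cost
$O((\log\log\log T)^2)\,c_0$. The algorithm undoes the three parts of the construction in
Section~\ref{sec:construction}: it passes from days to heights, from heights to scales, and from scales to an
interval of scales.

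We need two tools. Products of vectors are taken coordinatewise.

\begin{claim}\label{cl:merge}
Let $X$ be a finite set, and let $y(x)$, $x\in X$, be non-negative vectors with $\sum_xy_e(x)\le1$ for each
demand $e$. Write $y(Y):=\sum_{x\in Y}y(x)$. Start with the singleton clusters, and repeatedly merge two
current clusters. Then
\[ \sum_{\text{merged pairs }(Y,Y')}\hf\bigl(y(Y)\,y(Y')\bigr)\ \le\ 4\sum_{x\in X}\hf(y(x)). \]
\end{claim}
\begin{proof}
Choose independent uniform $\theta_x\in[0,1]$, and let $S_x:=\{e:y_e(x)>\theta_x\}$. Then
$\E f(S_x)=\hf(y(x))$. Put $S_Y:=\bigcup_{x\in Y}S_x$. By submodularity,
\[ f(S_Y\cap S_{Y'})\le f(S_Y)+f(S_{Y'})-f(S_{Y\cup Y'}). \]
Summed over all merges, the right-hand side telescopes to at most $\sum_xf(S_x)$.

A demand $e$ lies in $S_Y$ with probability at least $1-\exp(-y_e(Y))\ge y_e(Y)/2$. The sets $S_Y$ and
$S_{Y'}$ are independent. By Jensen's inequality and the monotonicity of $\hf$, we get
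$\E f(S_Y\cap S_{Y'})\ge\hf(y(Y)y(Y'))/4$.
\end{proof}

Let $\mu$ be a probability distribution on $2^k$ consecutive integers. Repeated halving defines the
{\em dyadic} intervals of this range, and we write $I^-$ and $I^+$ for the lower and upper halves of $I$. The
{\em heavy chain} of $\mu$ consists of $k$ nested dyadic intervals, of sizes $2^k,\ldots,2$. Each one after
the first is a half of largest mass of its predecessor.

\begin{claim}\label{cl:heavy}
If every point has mass less than $1/4$, then $\sum_I\mu(I^-)\mu(I^+)\ge3/32$, where $I$ ranges over the
heavy chain.
\end{claim}
\begin{proof}
Consider the intervals of the chain that have mass at least $1/4$. The heavier half of each has mass at least
$1/8$. The heavier half of the last one has mass less than $1/4$, so their lighter halves have total mass more
than $3/4$.
\end{proof}

Choose the least $\ell\ge1$ such that $T\le2^D$, where $D:=2^L$ and $L:=2^\ell$. Then
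$\ell=O(\log\log\log T)$ and $D=O(\log^2T)$. We pad the horizon to $2^D$ days. The padding is used only to
name intervals, and the algorithm never lists it.

\paragraph{From days to heights.}
If $y_e(t)\ge1/4$ for some day $t$, serve $e$ on such a day. This costs at most $4c_0$ in total.

The dyadic intervals of at least two days form a binary tree. We call them {\em nodes}, and a node with $2^h$
days has {\em height} $h$. For each remaining demand $e$, let $u_e(h)$ be the node of height $h$ on the heavy
chain of $y_e$. Define a probability distribution $\mu_e$ on the heights $1,\ldots,D$ by making $\mu_e(h)$
proportional to $y_e(u^-)\,y_e(u^+)$, where $u=u_e(h)$. We place the mass $\mu_e(h)$ on the node $u_e(h)$.

Each node now carries a vector indexed by the demands. Let $c_1$ be the sum of $\hf$ over these vectors. Apply
Claim~\ref{cl:merge} to the merges of sibling dyadic intervals. Together with Claim~\ref{cl:heavy}, it gives
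$c_1\le4\cdot\frac{32}3\,c_0\le43c_0$.

Call a height {\em admissible} for $e$ if it lies between the least and the greatest height in the support of
$\mu_e$.

\begin{claim}\label{cl:valid}
If $h$ is admissible for $e$ and $u=u_e(h)$, then the window of $e$ contains the first day of $u$, the last day
of $u$, or the last day of $u^-$.
\end{claim}
\begin{proof}
Let $h_0\le h\le h_1$ be the extreme heights in the support. The window meets $u_e(h_0)\subseteq u$, and it
meets both halves of $u_e(h_1)$. If $h=h_1$, it contains the last day of $u^-$. Otherwise it contains a day
inside $u$ and a day outside $u$, and hence the first or the last day of $u$.
\end{proof}

It therefore suffices to assign each remaining demand $e$ to a node $u_e(h)$ of admissible height. A set $S$
assigned to one node can then be served on three days, at cost at most $3f(S)$.

\paragraph{From heights to scales.}
If $\mu_e(h)\ge1/4$ for some $h$, assign $e$ to $u_e(h)$. The $f$-values of these sets total at most $4c_1$.

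For each remaining demand $e$, let $H_{L-1}\supset\cdots\supset H_0$ be the heavy chain of $\mu_e$, so that
$|H_s|=2^{s+1}$. Let $h_s$ be the largest height in $H_s^-$. It is an odd multiple of $2^s$, and we say that
nodes of such a height have {\em scale} $s$. Define a probability distribution $\nu_e$ on the scales
$0,\ldots,L-1$ by making $\nu_e(s)$ proportional to $\mu_e(H_s^-)\,\mu_e(H_s^+)$. We place the mass $\nu_e(s)$
on the node $u_e(h_s)$. If $\nu_e(s)>0$, then $h_s$ is admissible. Let $c_2$ be the sum of $\hf$ over the new
vectors at the nodes.

For a node $x$ whose height $h$ is a multiple of $2^s$, let the {\em block} $B_s(x)$ consist of $x$ and its
descendants of height greater than $h-2^s$. For each $s$, the blocks $B_s(x)$ partition the nodes.

\begin{claim}\label{cl:scales}
We have $c_2\le43c_1$.
\end{claim}
\begin{proof}
We apply Claim~\ref{cl:merge} to the $\mu$-vectors. The blocks $B_0(x)$ are singletons. To form $B_{s+1}(x)$,
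start with $B_s(x)$, and merge it in turn with $B_s(u)$ for each descendant $u$ that lies $2^s$ below $x$.
Each node $u$ of scale $s<L$ corresponds to exactly one such merge.

Suppose that $u=u_e(h_s)$. Then $e$ has mass $\mu_e(H_s^-)$ in $B_s(u)$. It has mass at least $\mu_e(H_s^+)$
in the other cluster of this merge, since that cluster contains $B_s(x)$. By Claim~\ref{cl:heavy}, $\nu_e(s)$
is at most $32/3$ times the product of these two masses. Claim~\ref{cl:merge} now gives the bound.
\end{proof}

\paragraph{Choosing a scale.}
If $\nu_e(s)\ge1/4$ for some $s$, assign $e$ to $u_e(h_s)$. The $f$-values of these sets total at most $4c_2$.

For each remaining demand $e$, the heavy chain of $\nu_e$ has $\ell$ intervals. By Claim~\ref{cl:heavy}, we
can choose a dyadic interval $J$ of scales with
\begin{equation}\label{eq:J}
\nu_e(J^-)\,\nu_e(J^+)\ge\frac3{32\ell}.
\end{equation}
Let $s:=\min J^+$, and write $H_{s-1}=(a,a+2^s]$. For $j\in J^-$ we have $a<h_j<a+2^s$. For $j\in J^+$ the
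height $h_j$ is a multiple of $2^s$, so either $h_j\le a$ or $h_j\ge a+2^s$.

If at least half of the mass $\nu_e(J^+)$ lies at heights at most $a$, send $e$ {\em down} to $u_e(a)$.
Otherwise, send it {\em up} to $u_e(a+2^s)$. In both cases the chosen height lies between two admissible
heights, so it is admissible.

Let $c(J)$ be the part of $c_2$ that comes from the nodes with scale in $J$.

\begin{claim}\label{cl:last}
Fix $J$, and group the demands that chose $J$ by their node and direction. The $f$-values of these groups total
at most $96\ell\,c(J)$.
\end{claim}
\begin{proof}
We use the $\nu$-vectors at the nodes with scale in $J$, and zero vectors at all other nodes.

A demand that is sent up to $x$ has mass at least $\nu_e(J^-)\ge3/(32\ell)$ in $B_s(x)$. These blocks are
disjoint and $\hf$ is subadditive, so the upward groups cost at most $\frac{32}3\ell\,c(J)$.

For the downward groups, process the nodes $x$ whose height is a multiple of $2^s$, from the bottom up. First
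merge $B_s(x)$ into one cluster. Then merge this cluster in turn with the whole subtree of each descendant $u$
that lies $2^s$ below $x$; each such subtree is already a cluster. A demand that is sent down to $u$ has mass at
least $\nu_e(J^-)$ in $B_s(x)$, and mass at least $\nu_e(J^+)/2$ in the subtree of $u$. By \eqref{eq:J}, its
coordinate in the product vector of this merge is at least $3/(64\ell)$. By Claim~\ref{cl:merge}, the downward
groups cost at most $4\cdot\frac{64}3\ell\,c(J)$.
\end{proof}

Every scale lies in $\ell$ dyadic intervals of size at least $2$, so $\sum_Jc(J)=\ell c_2$. The total cost is
therefore at most
\[ 4c_0+3\bigl(4c_1+4c_2+96\ell^2c_2\bigr)=O(\ell^2)\,c_0 . \]
The blocks and merges appear only in the analysis. The algorithm itself computes three heavy chains for each
demand, which takes polynomial time. This completes the proof of Theorem~\ref{thm:alg}.

\appendix

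\section{Reduction to Window Instances with a Short Horizon}

The reductions below follow~\cite{NS,BO}. We give the proof so that Theorem~\ref{thm:alg} is self-contained.
We may assume $N\ge2$.

\begin{claim}\label{cl:reduce}
Let $(x,y)$ be a solution of \eqref{jrplp} with ordering cost $Y$ and holding cost $H$. In polynomial time we
can compute orders of cost $O(Y)$, and window instances of total fractional cost $O(Y)$, each with horizon at
most $\min\{T,8N^2+1\}$. Together with these orders, any solutions of the window instances serve all demands at
holding cost at most $2H$.
\end{claim}
\begin{proof}
For a demand $e=(v,t)$, let $a$ be the last day with $\sum_{s=a}^tx^{vt}_s\ge1/2$. Then
$\sum_{s\le a}x^{vt}_s>1/2$. So serving $e$ in the window $[a,t]$ costs at most twice its fractional holding
cost. Let $y_e$ be the restriction of $x^{vt}$ to this window, rescaled to total mass $1$. Define $f$ of a set
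of demands to be $f$ of the set of their items. This gives a window instance of fractional cost at most $2Y$.

Demands with $f(\{e\})=0$ can be served for free. Split the others into classes
$U_j:=\{e:N^j\le f(\{e\})<N^{j+1}\}$, $j\in\mathbb{Z}$. Let $S$ be a set of demands, and let $j$ be the highest
class that it meets. The classes below $j-1$ involve at most $N$ items, so together they contribute at most
$N\cdot N^{j-1}\le f(S)$ to $\sum_if(S\cap U_i)$. Hence $\sum_if(S\cap U_i)\le3f(S)$. Applying this to level
sets shows that treating the classes separately at most triples the fractional cost.

Fix a class $U_j$, and let $\omega_t:=\max_{e\in U_j}y_e(t)$. Day $t$ has fractional cost at least
$N^j\omega_t$, while $f(U_j)\le N^{j+2}$. Scan the days in order. Whenever the sum of $\omega_t$ since the last
marked day reaches $N^2$, mark the current day and order all of $U_j$ on it. These orders cost at most the
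fractional cost of the class.

Every window without a marked day lies in a maximal run of unmarked days, and each such run has total $\omega$
less than $N^2$. Partition each run greedily into consecutive groups. Each group is a single day or has total
$\omega$ at most $1/4$, and any two consecutive groups together exceed $1/4$. A run then has at most $8N^2+1$
groups.

Each run becomes a window instance whose days are its groups. A demand keeps the groups that lie wholly in its
window. It loses at most two groups, neither of which is a single day, so it keeps mass at least $1/2$. Since
$\hf$ is subadditive, merging the days of each group and rescaling at most doubles the fractional cost. Finally,
orders from different instances that fall on the same day can be combined at no extra cost, because $f$ is
subadditive.
\end{proof}

\end{document}
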